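\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\cP{{\mathcal P}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\dist{{\rm dist}}
\newcommand\interior{{\rm Int}}
\newcommand\Lip{{\rm Lip}}

\begin{document}

\title[Failure of the closing lemma in H\"older classes]{Generalized interval exchanges with flips and the failure of the closing lemma in H\"older classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the closing lemma for vector fields is false in every H\"older class $C^{k,\alpha}$ with $k\geq1$ and $0<\alpha\leq1$, on every closed manifold of dimension at least three. In particular the $C^1$ theorem of Pugh does not extend to class $C^r$ for any non-integer $r>1$. The example is built over a generalized interval exchange transformation with flips and countably many branches, which is fixed by a period doubling renormalization. After a perturbation, the renormalization either continues forever or stops at a stage where no periodic orbit is possible.
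\end{abstract}

\maketitle

\section{Introduction}

When a circle homeomorphism is composed with all the rotations, the resulting family contains every rotation number. Statements of this kind are called \emph{full family theorems}. Martens and de Melo proved one for Lorenz maps \cite{MartensDeMelo}. Marchese and Palmisano proved one for \emph{generalized interval exchange transformations} (GIETs), which are first return maps of flows on surfaces: under a combinatorial assumption on the Rauzy class, every Rauzy path of a Keane interval exchange occurs in every full family \cite{MarchesePalmisano}. These theorems are global. They do not say how far one has to move in order to turn a given recurrent combinatorial type into a periodic one.

The local question is the \emph{closing problem}. Let $p$ be a recurrent point of a $C^r$ vector field $X$ on a closed manifold. Are there vector fields arbitrarily $C^r$-close to $X$ with a closed orbit passing arbitrarily close to $p$? Pugh proved that the answer is positive for $r=1$, see \cite{Pugh}, \cite{PughRobinson}. The version for diffeomorphisms with $r>1$ is the tenth problem in Smale's list \cite{Smale}. We refer to \cite{AnosovZhuzhoma} for a survey.

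Beyond class $C^1$, positive results use some additional structure. On orientable surfaces, Peixoto \cite{Peixoto} creates saddle connections by pushing all orbits to the same side. The same monotonicity gives the density of hyperbolic Lorenz maps \cite{MartensDeMelo}. It is lost when the return map has \emph{flips}, that is orientation reversing branches; see \cite{GutierrezPires} for partial results in this case. There are also closing lemmas for interval maps \cite{Young}, for Reeb flows in dimension three \cite{Irie} and for Hamiltonian diffeomorphisms of surfaces \cite{AsaokaIrie}.

The known negative results use either a non-compact phase space or a restricted class of perturbations. Gutierrez \cite{Gutierrez} gave a counterexample on the punctured torus, for the Whitney $C^2$ topology. Carroll \cite{Carroll} constructed a flow on the torus which cannot be closed by twist perturbations. Herman \cite{Herman} showed that closing on a prescribed energy surface can fail among Hamiltonian flows. To our knowledge, no counterexample was known for unrestricted perturbations on a closed manifold, for any $r>1$. In this paper we give one for every non-integer $r>1$.

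\subsection{Statement of results}
\label{SectionStatement}

Let $M$ be a closed smooth manifold of dimension $m$. Fix an integer $k\geq1$ and a real number $0<\alpha\leq1$, and set $r:=k+\alpha$. We denote by $\|\cdot\|_r$ the $C^{k,\alpha}$ norm of a vector field, computed in a finite atlas. For $\alpha<1$ this is the usual $C^r$ norm. A \emph{closed orbit} is a non-constant periodic orbit, and a point $p$ is \emph{recurrent} if it belongs to its own $\omega$-limit set.

\begin{theorem}
\label{TheoremMain}
Assume $m\geq3$. There exist a vector field $X$ on $M$ of class $C^{k,\alpha}$, which is $C^\infty$ outside one point, a recurrent point $p$ with $X(p)\not=0$, a neighborhood $\cU$ of $p$ and a number $\epsilon>0$ such that no vector field $Y$ with $\|Y-X\|_r<\epsilon$ has a closed orbit meeting $\cU$.
\end{theorem}

In particular the closing lemma fails in class $C^{1+\alpha}$ for arbitrarily small $\alpha>0$, so that Pugh's theorem is optimal in the H\"older scale. It also fails in class $C^{1,1}$. Moreover the orbit of $p$ cannot be closed by adding to $X$ a vector field which is small in the $C^\infty$ topology.

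The mechanism is one-dimensional. Fix $0<\sigma\ll\delta\ll1$, set $J_1:=[1-\delta,1+\delta]$, and consider the two-parameter family
\begin{equation}
\label{EquationModel}
f_{a,b}(y):=a+(1+\sigma b)(-1)^n(\sigma^{n+1}-y)
\quad\textrm{ for }\quad
y\in\sigma^nJ_1,\quad n\geq0.
\end{equation}
This is an affine interval exchange with countably many branches, every second one being a flip. The branches are separated by gaps, and an orbit which falls in a gap is lost. As long as $a$ lies well inside $J_1$, the second iterate near $0$, rescaled by $\sigma$, is the map $f_{a',b'}$ with
$$
a'=1+\sigma b-ab
\quad\textrm{ and }\quad
b'=2b+\sigma b^2.
$$
Thus $f_{1,0}$ is a fixed point of the renormalization. Lengths are divided by $\sigma$ at each step, and yet the distance of the parameters from $(1,0)$ grows only by a factor independent of $\sigma$. The reason is that an error in $a$ enters twice, with a flip in between. Since $J_1$ is narrow, at the first step where $a$ leaves $J_1$ it is still close to $1$. At that step $J_1$ is mapped near $0$ and all the other branches are mapped into a gap, so there is no periodic orbit. The family contains maps with periodic orbits, for instance for $a$ near $2$, but they are never reached from a neighborhood of $(1,0)$.

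We realize $f_{1,0}$ as a return map of a flow. The point where the branches accumulate becomes a zero of order $r$, near which the vector field is self-similar. Near this zero a perturbation is the sum of a polynomial and of a remainder which is small at every scale. The polynomial becomes dominant at small scales, and it could be used there to close the orbit. We prevent this by making the parameter $a$ extremely sensitive to each of its coefficients. The renormalization then stops long before the polynomial has any other effect.

\begin{remark}
The hypothesis $\alpha>0$ is used in an essential way: the self-similar structure has $C^{k,\alpha}$ norm of order one at every scale, so that a small perturbation cannot cancel it. We do not settle the closing problem in the classes $C^2,C^3,\dots,C^\infty$. We do not settle it for diffeomorphisms, nor for flows on surfaces.
\end{remark}

Some ingredients have a history. Infinitely many zeros are used to obstruct closing in \cite{Gutierrez} and \cite{Carroll}. The mirror symmetry in the filter of \S~\ref{SectionPieces} is the one of Wilson's plugs \cite{Wilson}. Period doubling Cantor sets were realized by self-similar constructions of finite smoothness in \cite{BowenFranks}. The cancellation produced by a branch of slope $-1$ is familiar from the renormalization of tent maps.

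\subsection{Contents of this paper}

In \S~\ref{SectionRenormalization} we study the renormalization of the parameters $(a,b)$ in the presence of a polynomial perturbation. In \S~\ref{SectionConstruction} we construct the vector field $X$ and state Theorem~\ref{TheoremPassages}, which describes the orbits of a perturbation at one given scale. In \S~\ref{SectionProofMain} we deduce Theorem~\ref{TheoremMain} from it. Theorem~\ref{TheoremPassages} is proved in \S~\ref{SectionPassages}.

\section{Renormalization of the interval exchange}
\label{SectionRenormalization}

Points of $\RR^m$ are written $(y,w,z)$, with $y,z\in\RR$ and $w\in\RR^{m-2}$. Let $B_\rho\subset\RR^{m-2}$ be the closed ball of radius $\rho$ centered at $0$, and set
$$
S:=[-3,3]\times B_2,
\qquad
Z:=S\times[-1,1],
\qquad
\Omega:=Z\setminus\interior\big(\tfrac12Z\big).
$$
The faces $z=-1$ and $z=1$ of the box $Z$ are called its \emph{bottom} and its \emph{top}. The set $\Omega$ is called the \emph{shell}.

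\subsection{The affine recursion}

Fix $0<\sigma<1/10$. For real numbers $a,b,s$ consider the following affine maps of $\RR^{m-1}$:
\begin{align*}
A_{a,b}(y,w)&:=\big(a+(1+\sigma b)y,\,0\big),
&
O(y,w)&:=(-\sigma y,\,0),
\\
U_s(y,w)&:=(\sigma+\sigma s-y,\,0),
&
I(y,w)&:=(y/\sigma,\,0).
\end{align*}
In the flow, $I$ will take an orbit inward by one scale and $O$ will take it outward by one scale. The map $U_s$ will be the turn from the inward to the outward direction, and $A_{a,b}$ the return. A direct computation gives
\begin{equation}
\label{EquationComposition}
I\circ A_{a,b}\circ U_s\circ A_{a,b}\circ O=A_{a',b'},
\end{equation}
where
\begin{equation}
\label{EquationRecursion}
a'=(1+\sigma b)(1+s)-ab
\quad\textrm{ and }\quad
b'=2b+\sigma b^2.
\end{equation}

\subsection{Polynomial perturbations}
\label{SectionPolynomials}

Let $\cP$ be the space of polynomial vector fields on $\RR^m$ of degree at most $k$. The norm $\|Q\|$ of $Q\in\cP$ is the sum of the absolute values of its coefficients. Define $\cS:\cP\to\cP$ by $\cS Q(x):=2^rQ(x/2)$, so that
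\begin{equation}
\label{EquationExpansion}
2^\alpha\|Q\|\leq\|\cS Q\|\leq2^r\|Q\|.
\end{equation}
Set $L:=1+\dim\cP$. For $1\leq i\leq L-1$ choose points $x_i\in\interior(\Omega)$ and unit vectors $e_i\in\RR^m$, and set $\Lambda_i(Q):=\langle Q(x_i),e_i\rangle$. We make the choice so that the functionals $\Lambda_i\circ\cS^i$ form a basis of the dual of $\cP$. This can be done one index at a time, because a non-zero polynomial does not vanish on an open set. Set $\Lambda_0:=0$ and extend the sequence by $\Lambda_{n+L}:=\Lambda_n$. Fix $C_0\geq1$ such that $|\Lambda_n(Q)|\leq C_0\|Q\|$ for all $n$ and $Q$.

\begin{lemma}
\label{LemmaObservation}
There is an integer $L_1\geq1$ such that for any $n\geq0$ and any $(b,Q)\in\RR\times\cP$ with $|b|+\|Q\|\geq1$ there exists $0\leq j<L_1$ with
$$
\big|\Lambda_{n+j}(\cS^jQ)-2^jb\big|\geq48\,C_0.
$$
\end{lemma}

\begin{proof}
The linear map $(b,Q)\mapsto\big(\Lambda_i(\cS^iQ)-2^ib\big)_{0\leq i<L}$ is injective. Indeed its first entry is $-b$, and when $b=0$ the other entries determine $Q$. Hence one of the entries has absolute value at least $c(|b|+\|Q\|)$, where $c>0$ is a constant. Apply this to the pair $(2^lb,\cS^lQ)$, where $n+l$ is a multiple of $L$ and $c\,2^{\alpha l}\geq48\,C_0$. By Equation~\eqref{EquationExpansion} this pair has norm at least $2^{\alpha l}$, and $l$ can be bounded independently of $n$.
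\end{proof}

We say that a real number $s$ is \emph{adapted} to $(n,Q)$ if $|s-\Lambda_n(Q)|\leq\|Q\|^2$. Assume that $s$ is adapted to $(n,Q)$, that $|a-1|\leq1/20$ and that $\xi:=|b|+\|Q\|\leq1/(2C_0)$. Then $|s|\leq2C_0\|Q\|\leq1$. By Equation~\eqref{EquationRecursion} we have $a'-1=s-ab+\sigma b(1+s)$, and therefore
\begin{align}
\label{EquationOneStep}
&|a'-1|\leq2C_0\xi,
\qquad
|b'|+\|\cS Q\|\leq(2^r+1)\xi,
\\
\label{EquationLinearPart}
&\big|a'-1-(\Lambda_n(Q)-b)\big|\leq\|Q\|^2+|a-1|\,|b|+2\sigma|b|.
\end{align}
It is important that the constants in these estimates do not depend on $\sigma$. They imply that $a$ leaves a small interval around $1$ without going far.

\begin{lemma}
\label{LemmaExit}
For any small enough $\delta_0>0$, setting $\delta:=12\,C_0\delta_0$, we have $\delta\leq1/20$ and the following holds for all $0<\sigma\leq\delta_0/2$. Let $(a_{n_0},b_{n_0},Q_{n_0})$ satisfy
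$$
|a_{n_0}-1|\leq\delta/4
\quad\textrm{ and }\quad
\delta_0<|b_{n_0}|+\|Q_{n_0}\|\leq2^{r+1}\delta_0.
$$
For $n_0\leq n<n_0+L_1$ set $Q_{n+1}:=\cS Q_n$, and define $(a_{n+1},b_{n+1})$ from $(a_n,b_n)$ by Equation~\eqref{EquationRecursion}, with any $s=s_n$ adapted to $(n,Q_n)$.
\begin{enumerate}
\item For $n_0\leq n\leq n_0+L_1$ we have $|a_n-1|\leq1/20$ and $|b_n|+\|Q_n\|\leq1$.
\item There is $N$ with $n_0<N\leq n_0+L_1$ and $|a_N-1|\geq3\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\Gamma:=2^{r+1}(2^r+1)^{L_1}$ and assume $2C_0\Gamma\delta_0\leq1/20$. By induction, Equation~\eqref{EquationOneStep} gives $|b_n|+\|Q_n\|\leq\Gamma\delta_0$ and $|a_n-1|\leq2C_0\Gamma\delta_0$ in the whole range. This proves Point (1).

Since $\sigma\leq\delta_0$, Equations~\eqref{EquationRecursion} and \eqref{EquationLinearPart} give, for $0\leq j<L_1$,
$$
a_{n_0+j+1}-1=\Lambda_{n_0+j}(\cS^jQ_{n_0})-2^jb_{n_0}+O(\delta_0^2),
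$$
where the implied constant depends only on $r$, $C_0$ and $L_1$. By Lemma~\ref{LemmaObservation}, for some $j$ the main term has absolute value at least $48\,C_0\delta_0=4\delta$. If $\delta_0$ is small the error is at most $\delta$, and Point (2) follows.
\end{proof}

From now on $\delta_0$ and $\delta$ are fixed as in Lemma~\ref{LemmaExit}.

\section{Construction of the vector field}
\label{SectionConstruction}

The construction depends on small positive parameters $\sigma,\mu,\tau$ and on a large parameter $T$, which will be chosen in this order. Consider the two \emph{slots} and their \emph{cores}
$$
J_0:=[-\sigma,2\sigma]\supset K_0:=\big[-\tfrac34\sigma,\tfrac74\sigma\big],
\qquad
J_1:=[1-\delta,1+\delta]\supset K_1:=\big[1-\tfrac\delta2,1+\tfrac\delta2\big].
$$
Set $J:=J_0\cup J_1$, and consider also the rectangles
$$
S^+:=\big[-\tfrac32,\tfrac12\big]\times B_1
\quad\textrm{ and }\quad
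S^-:=\big[-\tfrac32,\tfrac52\big]\times B_1.
$$

\subsection{The vector field in a shell}
\label{SectionPieces}

For each $i=0,\dots,L-1$ we define a smooth vector field $X_i$ on a neighborhood of $\Omega$. It is made of four kinds of pieces. Any copy of $Z$ used below has its own coordinates $(y,w,z)\in Z$, which are positively oriented.

\medskip

\emph{The boundary.} Let $E(y,w,z):=(-y,-w,1)$. We set $X_i(x):=E(x)$ near $\partial Z$ and $X_i(x):=2^{-r}E(2x)$ near $\partial(\frac12Z)$. The field $E$ points strictly outward on the top of $Z$ and strictly inward on all the other faces.

\medskip

\emph{The filter.} Place a small copy of $Z$ in $\interior(\Omega)$, away from the points $x_1,\dots,x_{L-1}$. In its coordinates we define $X_i$ to be
\begin{equation}
\label{EquationFilter}
\Phi(y,w,z):=\big(\psi_0(y)-z\,\psi(y),\;-w,\;z^2+h(y)\big),
\end{equation}
where the smooth functions $h,\psi,\psi_0$ are chosen as follows.
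\begin{itemize}
\item We have $|h|\leq1/2$, with $h>0$ in the interior of $J$ and $h<0$ outside $J$.
\item The function $\psi$ vanishes on $J$ and for $|y|\geq2$. Immediately to the right of each slot it is positive, and immediately to the left it is negative.
\item The function $\psi_0$ vanishes on $[-2,2]$, and $\psi_0(\pm3)=\mp1$.
\end{itemize}
Like $E$, the field $\Phi$ points strictly outward on the top and strictly inward on the other faces. An orbit entering the bottom with $y\in\interior(J)$ reaches the top with the same value of $y$.

\medskip

\emph{The sensor.} For $i\geq1$ let $\Theta_i$ be a rotation of $\RR^m$ whose first column is $-e_i$. The sensor is the box $x_i+\tau\Theta_iZ$, which lies in $\interior(\Omega)$ and is disjoint from the filter when $\tau$ is small. In its coordinates we define $X_i$ to be
\begin{equation}
\label{EquationSensor}
\frac{1}{1+T\chi(z)}\,\frac{\partial}{\partial z},
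\end{equation}
where $\chi\geq0$ is a fixed smooth function with integral $1$ and support in $(-1,1)$. For $i=0$ we use the same box as for $i=1$, with the field $\partial/\partial z$.

\medskip

\emph{The tubes.} Let $J_0'$ and $J_1'$ be the closed neighborhoods of $J_0$ and $J_1$ of radius $\sigma/4$. Let $\hat w$ be obtained from $w$ by changing the sign of its first coordinate. We connect the boxes by five disjoint flow boxes, called tubes, with the following transition maps.
$$
\begin{array}{c|l|l|l}
&\textrm{from}&\textrm{to the}&\textrm{image of }(y,w)\\
\hline
1&S^-\textrm{ in the bottom of }Z&\textrm{bottom of the filter}&(y,w)\\
2&J_0'\times B_2\textrm{ in the top of the filter}&\textrm{bottom of }\frac12Z&(y/\sigma,\mu w)\\
3&J_1'\times B_2\textrm{ in the top of the filter}&\textrm{bottom of the sensor}&(y,w/4)\\
4&[\frac12,\frac32]\times B_1\textrm{ in the top of the sensor}&\textrm{top of }Z&(\sigma-y,\mu\hat w)\\
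5&\textrm{the whole top of }\frac12Z&\textrm{top of }Z&(-\sigma y,\mu\hat w)
\end{array}
$$
Each tube is built over a slightly larger rectangle in the same hyperplane, and near its ends it agrees with the fields already defined. Such tubes exist because the transition maps are affine with positive determinant, and the images of tubes 4 and 5 are disjoint. Indeed one can shrink each rectangle to a small disc, carry the disc along an arc while turning it by a path in ${\rm GL}^+(m-1,\RR)$, and expand it at the other end. Since $m\geq3$, the arcs can be chosen disjoint from each other and from the interiors of the filter and of the sensor. The tubes do not depend on $T$.

\medskip

Finally we extend $X_i$ smoothly to the rest of the shell, in an arbitrary way. The orbits that we follow never use this extension.

\subsection{The vector field on the manifold}

Set $X_{n+L}:=X_n$ and $Z_n:=2^{-n}Z$ for $n\geq0$. Define $X$ on $Z$ by $X(0):=0$ and
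$$
X(2^{-n}x):=2^{-nr}X_n(x)
\quad\textrm{ for }\quad
x\in\Omega,\quad n\geq0.
$$
The definitions match near the boundaries of the shells. Denote by $\Sigma_n^-$ and $\Sigma_n^+$ the bottom and the top of $Z_n$, both with the coordinates $(y,w)\in S$ inherited from $Z$. Outside $Z$ we add one more tube, from $S^+\subset\Sigma_0^+$ to $\Sigma_0^-$, with transition map $(y,w)\mapsto(y+1,\mu w)$. We regard a large ball of $\RR^m$, containing $2Z$ and this tube, as a chart of $M$, and we extend $X$ smoothly to the rest of $M$.

\begin{proposition}
\label{PropositionRecurrence}
The vector field $X$ is of class $C^{k,\alpha}$, and it is $C^\infty$ outside the origin. The point $p:=(0,0)\in\Sigma_0^+$ is recurrent.
\end{proposition}

\begin{proof}
On $Z$ we have $X(2^{-L}x)=2^{-Lr}X(x)$. Hence $|D^jX(x)|\leq C_j|x|^{r-j}$ for all $j$ and all $x\not=0$. It follows that $X$ is $C^k$ and that $D^kX$ is $\alpha$-H\"older. To compare $D^kX(x)$ and $D^kX(x')$, use the bound with $j=k+1$ if $|x-x'|\leq|x|/2$, and the bound with $j=k$ otherwise.

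We claim that for any $n$ and any $y\in[-\frac32,\frac12]$ the forward orbit of $(y,0)\in\Sigma_n^+$ contains $(y+1,0)\in\Sigma_n^-$. This holds for $n=0$. If it holds for $n$, then the orbit of $(y,0)\in\Sigma_{n+1}^+$ passes successively through the points with $w=0$ and first coordinate
$$
-\sigma y\textrm{ in }\Sigma_n^+,\quad
1-\sigma y\textrm{ in }\Sigma_n^-,\quad
\sigma-1+\sigma y\textrm{ in }\Sigma_n^+,\quad
\sigma+\sigma y\textrm{ in }\Sigma_n^-,\quad
1+y\textrm{ in }\Sigma_{n+1}^-.
$$
The claim follows by induction.

The backward orbit of $p$ runs through the tubes of type 5. It contains all the points $(0,0)\in\Sigma_n^+$ and converges to the origin. By the claim, the orbit of $p$ also contains $(1,0)\in\Sigma_n^-$, then $(\sigma-1,0)\in\Sigma_n^+$, and then $p_n:=\big((-\sigma)^n(\sigma-1),0\big)\in\Sigma_0^+$. The points $p_n$ are distinct, they lie in the forward orbit of $p$, and they converge to $p$. Thus $p$ is recurrent.
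\end{proof}

On the intervals $\sigma^n\interior(J_1)\times\{0\}$, the return map of $X$ to $\Sigma_0^-$ is the interval exchange $f_{1,0}$ of Equation~\eqref{EquationModel}.

\subsection{Passages of a perturbed vector field}

Let $Y$ be a vector field of class $C^{k,\alpha}$. Let $P\in\cP$ be the Taylor polynomial of order $k$ of $Y-X$ at the origin, and set
\begin{equation}
\label{EquationQn}
Q_n:=\frac{T}{\tau\sigma}\,\cS^nP,
\qquad\textrm{so that}\qquad
Q_{n+1}=\cS Q_n.
\end{equation}
We say that a forward orbit of $Y$ is \emph{trapped} if from some time on it stays in the filter of one of the shells. Set $\beta:=\min\{1,r-1\}$. For a map $G$ defined on a compact convex set we write
$$
\|G\|:=\sup|G|+\sup|DG|+[DG]_\beta,
$$
where $[\,\cdot\,]_\beta$ is the $\beta$-H\"older seminorm. The following is the main technical result of this paper.

\begin{theorem}
\label{TheoremPassages}
Let $\sigma$ be small enough and let $0<\eta\leq\sigma^2$. One can choose $\mu,\tau,T$ and $\epsilon_0>0$ so that the following holds for any $Y$ with $\|Y-X\|_r\leq\epsilon_0$.

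The orbits of $Y$ define a transition map $R_0$ from $S^+\subset\Sigma_0^+$ to $\Sigma_0^-$, with $\|R_0-A_{1,0}\|\leq\eta$. Moreover, for any $n\geq0$ with $\|Q_n\|\leq1$ there is a number $s_n$, adapted to $(n,Q_n)$, with the properties below.
\begin{enumerate}
\item An orbit can leave $Z_{n+1}$ only through $\Sigma_{n+1}^+$. The orbits define a transition map $O_n$ from the whole of $\Sigma_{n+1}^+$ to $\Sigma_n^+$, with $\|O_n-O\|\leq\eta$.
\item If the forward orbit of $(y,w)\in S^-\subset\Sigma_n^-$ is not trapped, then one of the following holds.
\begin{itemize}
\item We have $\dist(y,J_0)\leq\eta$, and the orbit reaches $\Sigma_{n+1}^-$ within distance $\eta$ of $I(y,w)$.
\item We have $\dist(y,J_1)\leq\eta$, and the orbit reaches $\Sigma_n^+$ within distance $\eta$ of $U_{s_n}(y,w)$.
\end{itemize}
\item The orbits define transition maps $I_n$ from $K_0\times B_1\subset\Sigma_n^-$ to $\Sigma_{n+1}^-$, and $U_n$ from $K_1\times B_1\subset\Sigma_n^-$ to $\Sigma_n^+$. They satisfy $\|I_n-I\|\leq\eta$ and $\|U_n-U_{s_n}\|\leq\eta$.
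\end{enumerate}
\end{theorem}

\section{Proof of the main Theorem}
\label{SectionProofMain}

In this section we prove Theorem~\ref{TheoremMain}, assuming Theorem~\ref{TheoremPassages}. The letter $C$ denotes constants which do not depend on $\sigma$, on $n$ or on $Y$. Take $\sigma\leq\delta_0/2$ small, and set
\begin{equation}
\label{EquationConstants}
\kappa:=\sigma^2(\sigma/8)^{L_1}
\quad\textrm{ and }\quad
\eta:=\sigma^2\kappa.
\end{equation}
Let $X$ and $\epsilon_0$ be given by Theorem~\ref{TheoremPassages}. Choose $0<\epsilon\leq\epsilon_0$ so small that $\|Y-X\|_r<\epsilon$ implies $\|Q_0\|\leq\delta_0$, and fix such a vector field $Y$. All orbits in this section are orbits of $Y$.

\begin{definition}
We say that level $n$ has \emph{return $(a,b)$ with error $e$} if the forward orbit of any $(y,w)\in S^+\subset\Sigma_n^+$ either is trapped or contains a point of $\Sigma_n^-$ within distance $e$ of $A_{a,b}(y,w)$. We say that level $n$ has \emph{smooth return $(a,b)$} if there is a map $R_n$ from $S^+\subset\Sigma_n^+$ to $\Sigma_n^-$, sending each point to a point of its forward orbit, such that $\|R_n-A_{a,b}\|\leq\kappa$.
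\end{definition}

A smooth return is a return with error $\kappa$. By Theorem~\ref{TheoremPassages}, level $0$ has smooth return $(1,0)$.

\subsection{Preliminary Lemmas}

In the next two Lemmas, $(a',b')$ is given by Equation~\eqref{EquationRecursion} with $s=s_n$. The first one applies while the orbits stay in the cores of the slots. It shows that the non-affine part of the return does not accumulate from one level to the next.

\begin{lemma}
\label{LemmaSmoothStep}
Assume that level $n$ has smooth return $(a,b)$, with $|a-1|\leq\delta/4$ and $|b|+\|Q_n\|\leq\delta_0$. Then level $n+1$ has a smooth return $(\tilde a,\tilde b)$ with
$$
|\tilde a-1|\leq\delta/4
\quad\textrm{ and }\quad
|\tilde b|+\|Q_{n+1}\|\leq2^{r+1}\delta_0.
$$
\end{lemma}

\begin{proof}
Set $D:=[-2\sigma,2\sigma]\times B_1$. We have $O_n(S^+)\subset D$. Since $\sigma\leq\delta/24$, we have $R_n(D)\subset K_1\times B_1$, and $U_n$ maps the latter set into $S^+$. Hence $G:=R_n\circ U_n\circ R_n$ is defined on $D$. We will use the elementary inequality
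\begin{equation}
\label{EquationHolder}
[D(F_1\circ F_2)]_\beta\leq[DF_1]_\beta\,\Lip(F_2)^{1+\beta}+\Lip(F_1)\,[DF_2]_\beta.
\end{equation}
The three factors of $G$ are $2$-Lipschitz and $\kappa$-close to affine maps. Therefore
$$
\|G-A_{a,b}\circ U_{s_n}\circ A_{a,b}\|\leq C\kappa.
$$

Set $H:=G\circ O_n$ on $S^+$, and let $H^y$ be its first component. We have $\Lip(O_n)\leq2\sigma$, $|\partial_wO_n|\leq\eta$ and $[DO_n]_\beta\leq\eta$. Using Equations~\eqref{EquationComposition} and \eqref{EquationHolder}, we get
\begin{align}
\label{EquationH1}
&\big|H-\sigma A_{a',b'}\big|\leq C\kappa,
&&\big|\partial_yH^y-\sigma(1+\sigma b')\big|\leq C(\sigma\kappa+\eta),
\\
\label{EquationH2}
&|\partial_wH|\leq C\eta,
&&[DH]_\beta\leq C(\sigma^{1+\beta}\kappa+\eta).
\end{align}
By Equation~\eqref{EquationOneStep} we have $|a'-1|\leq2C_0\delta_0$ and $|b'|\leq(2^r+1)\delta_0$. Thus Equation~\eqref{EquationH1} implies $H(S^+)\subset K_0\times B_1$, and we can set $R_{n+1}:=I_n\circ H$. This map sends each point of $S^+\subset\Sigma_{n+1}^+$ to a point of its forward orbit.

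Define $\tilde a$ and $\tilde b$ by
$$
\tilde a:=H^y(0)/\sigma
\quad\textrm{ and }\quad
1+\sigma\tilde b:=\partial_yH^y(0)/\sigma.
$$
We have $I\circ H=(H^y/\sigma,0)$ and $\|(I_n-I)\circ H\|\leq C\eta$. Hence Equation~\eqref{EquationH2} and Taylor's formula give
$$
\|R_{n+1}-A_{\tilde a,\tilde b}\|
\leq C\,\frac{\sigma^{1+\beta}\kappa+\eta}{\sigma}
=C(\sigma^\beta+\sigma)\kappa\leq\kappa,
$$
provided that $\sigma$ is small. Finally, by Equation~\eqref{EquationH1} both $|\tilde a-a'|$ and $|\tilde b-b'|$ are at most $C\kappa/\sigma\leq\delta_0$. The required bounds follow from Equation~\eqref{EquationOneStep}, since $3C_0\delta_0=\delta/4$ and $2^r+2\leq2^{r+1}$.
\end{proof}

The second Lemma allows the orbits to pass near the edges of the slots. It loses precision, and it will be used at most $L_1$ times.

\begin{lemma}
\label{LemmaRoughStep}
Assume that level $n$ has return $(a,b)$ with error $e\in[\eta,\sigma^2]$, and that $\|Q_n\|\leq1$. Assume also that $|a-1|,|a'-1|\leq1/20$ and $|b|,|b'|\leq1$. Then level $n+1$ has return $(a',b')$ with error $8e/\sigma$.
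\end{lemma}

\begin{proof}
Take $q\in S^+\subset\Sigma_{n+1}^+$ whose forward orbit is not trapped, and write $A:=A_{a,b}$. This map has Lipschitz constant at most $1+\sigma$. We follow the orbit of $q$ using Points (1) and (2) of Theorem~\ref{TheoremPassages}.

It reaches $\Sigma_n^+$ within $\eta$ of $O(q)$, at a point of $S^+$. It then reaches $\Sigma_n^-$ within $e+2\eta$ of $AO(q)$. The first coordinate of this point lies in $[0.9,1.1]$, so the second alternative of Point (2) holds. Hence the orbit reaches $\Sigma_n^+$ within $e+3\eta$ of $U_{s_n}AO(q)$, again at a point of $S^+$. It then reaches $\Sigma_n^-$ within $3e+4\eta$ of $AU_{s_n}AO(q)=\sigma A_{a',b'}(q)$. This point is close to $0$, so the first alternative of Point (2) holds. Hence the orbit reaches $\Sigma_{n+1}^-$ within $(3e+4\eta)/\sigma+\eta\leq8e/\sigma$ of $A_{a',b'}(q)$.
\end{proof}

\begin{lemma}
\label{LemmaDescent}
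Assume that level $n$ has return $(a,b)$ with error at most $\sigma^2$, where $|a-1|\leq1/20$ and $|b|+\|Q_n\|\leq1$. Let $\gamma$ be an orbit which is not trapped. If $\gamma$ meets $S^-\subset\Sigma_n^-$, then it meets $S^-\subset\Sigma_{n+1}^-$.
\end{lemma}

\begin{proof}
Apply Point (2) of Theorem~\ref{TheoremPassages}. In the first alternative we are done, because $\sigma^{-1}J_0=[-1,2]$ and $\eta\leq\sigma^2$. In the second alternative $\gamma$ reaches $\Sigma_n^+$ at a point of $[-1.1,-0.9]\times B_1\subset S^+$. It then comes back to $\Sigma_n^-$ at a point of $[-\frac14,\frac14]\times B_1$. For this point the first alternative must hold.
\end{proof}

\subsection{Proof of Theorem~\ref{TheoremMain}}

Let $p$ be the recurrent point of Proposition~\ref{PropositionRecurrence}. It lies in the interior of $S^+\subset\Sigma_0^+$, where $X$ is transverse. Reducing $\epsilon$ if necessary, there is a neighborhood $\cU$ of $p$, independent of $Y$, such that any orbit meeting $\cU$ crosses $S^+\subset\Sigma_0^+$.

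Suppose that a closed orbit $\gamma$ meets $\cU$. Since $\gamma$ crosses $\Sigma_0^+$, it is not contained in $Z_0$. In particular it is not trapped. Moreover, applying $R_0$ we see that $\gamma$ meets $S^-\subset\Sigma_0^-$.

Start from $(a_0,b_0):=(1,0)$ and apply Lemma~\ref{LemmaSmoothStep} as long as $|b_n|+\|Q_n\|\leq\delta_0$. This gives smooth returns $(a_n,b_n)$ with $|a_n-1|\leq\delta/4$. We consider two cases.

\smallskip

\emph{Case (1): the process never stops.} The sequence $Q_n$ is bounded, so $P=0$ by Equations~\eqref{EquationExpansion} and \eqref{EquationQn}. In particular $Y(0)=0$. On the other hand, by Lemma~\ref{LemmaDescent} the compact set $\gamma$ meets every $Z_n$, and hence it contains the origin. This is absurd, because a closed orbit contains no zero.

\smallskip

\emph{Case (2): the process stops at level $n_0$.} Then level $n_0$ has smooth return $(a_{n_0},b_{n_0})$, with
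$$
|a_{n_0}-1|\leq\delta/4
\quad\textrm{ and }\quad
\delta_0<|b_{n_0}|+\|Q_{n_0}\|\leq2^{r+1}\delta_0.
$$
For $n_0\leq n<n_0+L_1$ define $(a_{n+1},b_{n+1})$ by Equation~\eqref{EquationRecursion}, using the numbers $s_n$ of Theorem~\ref{TheoremPassages}. By Point (1) of Lemma~\ref{LemmaExit} these numbers are defined and Lemma~\ref{LemmaRoughStep} applies at each step. Thus for $n_0\leq n\leq n_0+L_1$ level $n$ has return $(a_n,b_n)$ with error $\kappa(8/\sigma)^{n-n_0}$. By Equation~\eqref{EquationConstants} this error is at most $\sigma^2$. By Point (2) of Lemma~\ref{LemmaExit} there is $N$ in this range with
$$
3\delta\leq|a_N-1|\leq1/20.
$$

Lemma~\ref{LemmaDescent}, applied at the levels $0,\dots,N$, shows that $\gamma$ meets $Z_{N+1}$. Being closed, $\gamma$ must leave $Z_{N+1}$. By Point (1) of Theorem~\ref{TheoremPassages} it does so through $\Sigma_{N+1}^+$, and it then reaches $\Sigma_N^+$ at a point of $S^+$ whose first coordinate has absolute value at most $3\sigma+\eta$. Afterwards it reaches $\Sigma_N^-$ at a point $(y,w)\in S^-$ with
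$$
|y-a_N|\leq(1+\sigma)(3\sigma+\eta)+\sigma^2\leq4\sigma\leq\delta.
$$
Therefore $\dist(y,J)\geq\delta>\eta$. By Point (2) of Theorem~\ref{TheoremPassages} the orbit $\gamma$ is trapped, which is absurd.

\smallskip

In both cases we have a contradiction. Theorem~\ref{TheoremMain} is proved. \qed

\begin{remark}
In Case (2) nothing is used about the dynamics of $Y$ inside $Z_{N+1}$, where $Y$ need not be close to $X$ after rescaling. We only use that orbits come out of this box through its top.
\end{remark}

\begin{remark}
The point $p$ is recurrent only in forward time. Its forward orbit is dense in the compact invariant set $\omega(p)$, which contains $p$. By Baire's Theorem a residual subset of $\omega(p)$ consists of points whose forward and backward orbits are both dense in $\omega(p)$. Some of these points lie in $\cU$. Hence Theorem~\ref{TheoremMain} also holds for a point which is recurrent in both directions.
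\end{remark}

\section{Passages through a shell}
\label{SectionPassages}

In this section we prove Theorem~\ref{TheoremPassages}. Most of it follows from the standard fact that the transition map of a compact flow box of a smooth vector field changes by $O(\|V\|)$, in the norm $\|\cdot\|$, when a small field $V$ of class $C^{1,\beta}$ is added. This is Gronwall's inequality applied to the equation and to its first variation. Two places need a separate argument: the sensor, and the edges of the slots in the filter.

\subsection{The filter}

An orbit near the edge of a slot can stay in the filter for an arbitrarily long time. We show that a perturbation cannot use this time to displace it.

\begin{lemma}
\label{LemmaFilter}
For any small $\zeta>0$ there is $\epsilon_1>0$ with the following property. Let $\Phi'$ be a $C^1$ vector field with $\sup_Z|\Phi'-\Phi|\leq\epsilon_1$, where $\Phi$ is given by Equation~\eqref{EquationFilter}. An orbit of $\Phi'$ entering $Z$ at a point $(y,w)$ of the bottom either stays in $Z$ forever, or leaves through a point $(y',w')$ of the top. In the second case
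$$
\dist(y,J)\leq2\zeta
\quad\textrm{ and }\quad
|y'-y|\leq4\zeta.
$$
\end{lemma}

\begin{proof}
If $\epsilon_1$ is small, orbits can leave $Z$ only through the top. Write $d(y):=\dist(y,J)$. For small $\zeta$, on the set $\{\zeta\leq d\leq2\zeta\}$ the function $d$ is smooth and $\psi\not=0$, and along the orbits of $\Phi$ we have $\dot d=-z|\psi(y)|$. Choose $0<\lambda<\zeta$ such that $\lambda^2+h<0$ on this set, and consider
$$
\cT^\pm:=\big\{(y,w,z)\in Z\ ;\ \pm z\geq0,\quad d(y)\geq\zeta,\quad d(y)\pm z\geq\zeta+\lambda\big\}.
$$
We examine the three constraints defining $\cT^-$, at the points of $\cT^-$ where they are equalities.
\begin{itemize}
\item If $z=0$, then $d\geq\zeta$ and $\dot z=h(y)<0$.
\item If $d=\zeta$, then $z\leq-\lambda$ and $\dot d\geq\lambda|\psi(y)|>0$.
\item If $d-z=\zeta+\lambda$, then $|z|\leq\lambda$ and $\zeta\leq d\leq2\zeta$, so that $\dot d-\dot z\geq-\lambda^2-h(y)>0$.
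\end{itemize}
These strict inequalities hold on compact sets, so they persist for $\Phi'$. Hence an orbit of $\Phi'$ which meets $\cT^-$ stays in $\cT^-$ forever. In the same way, at the points of $\cT^+$ where one of its constraints is an equality, the corresponding function $z$, $d$ or $d+z$ is strictly decreasing. Hence an orbit coming from the bottom never meets $\cT^+$.

Consider now an orbit going from the bottom to the top. It avoids $\cT^-\cup\cT^+$, and this union contains $\{d\geq2\zeta\}$. Thus $d<2\zeta$ along the whole passage.

On the set where $y\in J$ and $\dist(y,\partial J)\geq\zeta$, the field $\Phi'$ satisfies $|\dot y|\leq\epsilon_1$ and $\dot z\geq c$, where $c>0$ depends on $\zeta$ but not on $\epsilon_1$. Take $\epsilon_1\leq c\zeta/4$. Suppose that at some time the orbit has $y\in J$ and $\dist(y,\partial J)\geq2\zeta$. Then it stays in the above set during the whole passage, which lasts at most $2/c$, and so $|y'-y|\leq\zeta$. Otherwise the first coordinate stays within $2\zeta$ of one endpoint of $J$, and $|y'-y|\leq4\zeta$.
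\end{proof}

\subsection{The sensor}

Set $V:=Y-X$. After rescaling the $n$-th shell to $\Omega$ and multiplying time by a constant, $Y$ becomes $X_n+V_n$, where $V_n(x):=2^{nr}V(2^{-n}x)$. If $\|V\|_r\leq\epsilon_0$, then Taylor's formula gives $|D^j(V-P)(x)|\leq C\epsilon_0|x|^{r-j}$ for $j\leq k$, and $D^k(V-P)$ has $\alpha$-H\"older seminorm at most $C\epsilon_0$. These bounds are invariant under the rescaling. Hence, on $2Z$ and uniformly in $n$,
\begin{equation}
\label{EquationTaylor}
\Big\|V_n-\frac{\tau\sigma}{T}\,Q_n\Big\|\leq C\epsilon_0.
\end{equation}
In particular, if $\|Q_n\|\leq1$ then
\begin{equation}
\label{EquationSmall}
\|V_n\|\leq C(T^{-1}+\epsilon_0).
\end{equation}
Thus the perturbation is negligible everywhere in the shell, except in the sensor, where the flow is slow.

\begin{lemma}
\label{LemmaSensor}
Assume that $\sigma$ is small and $\|Q_n\|\leq1$, and that $\tau$, $T^{-1}$ and $\epsilon_0T/\tau$ are small. The orbits of $X_n+V_n$ define a transition map $F_n$ from $[\frac34,\frac54]\times B_{3/4}$ in the bottom of the sensor to its top. There are a number $s_n$ adapted to $(n,Q_n)$ and a vector $t_n\in\RR^{m-2}$ with $|t_n|\leq C\sigma$ such that
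$$
\big\|F_n-{\rm Id}-(-\sigma s_n,t_n)\big\|\leq C\big(\tau+T^{-1}+\epsilon_0T/\tau\big).
$$
Here $C$ depends only on $m$, $r$ and $\chi$.
\end{lemma}

\begin{proof}
Let $i\in\{0,\dots,L-1\}$ be congruent to $n$ modulo $L$. If $i=0$, take $s_n:=0$ and $t_n:=0$, and use Equation~\eqref{EquationTaylor}. Assume $i\geq1$. Write the field in the coordinates $u\in Z$ of the sensor, and multiply it by $1+T\chi(z)$, which does not change the orbits. By Equation~\eqref{EquationSensor} we get
$$
\frac{\partial}{\partial z}+\frac{1+T\chi(z)}{\tau}\,\Theta_i^{-1}V_n(x_i+\tau\Theta_iu).
$$
Set $v=(v_y,v_w,v_z):=\sigma\,\Theta_i^{-1}Q_n(x_i)$. By Equation~\eqref{EquationTaylor}, the field above differs from $\partial/\partial z+\chi(z)v$ by at most $C(\tau+T^{-1}+\epsilon_0T/\tau)$ in the norm $\|\cdot\|$. We have $|v|\leq C\sigma\|Q_n\|$, and the transition map of $\partial/\partial z+\chi(z)v$ is the translation by
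$$
(-\sigma s_n,t_n):=(v_y,v_w)\int_{-1}^1\frac{\chi(z)}{1+\chi(z)v_z}\,dz.
$$
The integral equals $1+O(\sigma\|Q_n\|)$. The first column of $\Theta_i$ is $-e_i$, so $v_y=-\sigma\Lambda_n(Q_n)$. Therefore $|s_n-\Lambda_n(Q_n)|\leq C\sigma\|Q_n\|^2$, and $s_n$ is adapted to $(n,Q_n)$ when $\sigma$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{TheoremPassages}}

The numbers $\sigma$ and $\eta$ are given, and the field $\Phi$ depends only on $\sigma$ and $\delta$. We make the remaining choices in the following order.

\smallskip

\emph{Choice of $\zeta$.} Take $\zeta\leq\sigma\eta/100$ small enough for Lemma~\ref{LemmaFilter}, and let $\epsilon_1$ be the corresponding constant.

\smallskip

\emph{Choice of $\mu$.} Consider the transition maps of $X$ in the statement: $R_0$, $O_n$, and the maps $I_n$ and $U_n$ on the cores. Their first components are exactly those of $A_{1,0}$, $O$, $I$ and $U_0$, because $y$ is constant along the orbits of $\Phi$ over $J$. Their second components are $\mu$ times smooth functions which do not depend on $\mu$, $\tau$ or $T$. Take $\mu\leq\eta/100$ so small that these second components have norm at most $\eta/10$.

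\smallskip

\emph{Choice of $\tau$.} The unperturbed transition maps before and after the sensor, read in the coordinates of the boxes, do not depend on $\tau$. Hence we can take $\tau$ so small that the term $C\tau$ in Lemma~\ref{LemmaSensor} contributes at most $\eta/10$ to the estimates below. The tubes are now fixed.

\smallskip

\emph{Choice of $T$ and $\epsilon_0$.} Take $T$ large, and then $\epsilon_0$ small. There are only $L$ different shells. By Equation~\eqref{EquationSmall}, at any level with $\|Q_n\|\leq1$ we can ensure the following.
\begin{itemize}
\item The field $X_n+V_n$ crosses the faces of $\frac12Z$ in the same directions as $X_n$.
\item In the coordinates of the filter it is $\epsilon_1$-close to $\Phi$.
\item Its transition maps along the tubes, and through the filter over a neighborhood of the cores, are as close as we wish to those of $X_n$ in the norm $\|\cdot\|$.
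\item The terms $T^{-1}$ and $\epsilon_0T/\tau$ in Lemma~\ref{LemmaSensor} are as small as we wish.
\end{itemize}
For small $\epsilon_0$, the transition map of the tube outside $Z$ is also as close as we wish to that of $X$.

\smallskip

The statement on $R_0$ follows at once, and Point (1) follows from the first item and from the estimate along tube 5.

For Point (3), the map $I_n$ is the composition of tube 1, of the filter and of tube 2. The map $U_n$ is the composition of tube 1, of the filter, of tube 3, of the sensor and of tube 4. Tube 4 turns the translation by $(-\sigma s_n,t_n)$ into the translation by $(\sigma s_n,\mu\hat t_n)$, whose second component is negligible. This gives both estimates in Point (3).

For Point (2), an orbit starting in $S^-$ follows tube 1 and enters the filter. If it is not trapped, then by Lemma~\ref{LemmaFilter} its initial coordinate $y$ satisfies $\dist(y,J)\leq3\zeta$, and it leaves the filter with first coordinate within $5\zeta$ of $y$. Thus it leaves through $J_0'\times B_2$ or through $J_1'\times B_2$. In the first case it follows tube 2, and in the second case it follows tube 3, the sensor and tube 4. The error $5\zeta$ is multiplied by at most $1/\sigma$, and $5\zeta/\sigma\leq\eta/20$. The last tube makes the second coordinate smaller than $\eta/10$. This gives the two alternatives in Point (2). Theorem~\ref{TheoremPassages} is proved. \qed

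\end{document}
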